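\documentclass[11pt, oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}[theoremx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{convention}[equation]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fg}{\mathfrak{g}}
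\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\opn}[1]{\operatorname{#1}}

\title[Uniform non-vanishing for unitary groups]{On the uniform non-vanishing of periods and central $L$-values for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every automorphic representation of a definite unitary group $\opn{U}(N)$ with cuspidal base-change has a twist by a form on $\opn{U}(N-1)$ with non-zero central $L$-value, of any prescribed interlacing weight and of level bounded independently of both weights. This follows from a $p$-adic estimate for Hecke eigenforms which is uniform in the weight and involves no slope condition.
\end{abstract}

\maketitle

\tableofcontents

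\section{Introduction}

Central values of automorphic $L$-functions are expected to govern Selmer groups, and the known results in this direction usually begin with the hypothesis that some automorphic period is non-zero. The same hypothesis decides whether a $p$-adic $L$-function carries any information. For example, Graham \cite{Graham} interpolates unitary Friedberg--Jacquet periods along families of small slope, using the fact that $\opn{GL}_n \times \opn{GL}_n$ is spherical in $\opn{GL}_{2n}$. If such a function is non-zero, then the periods are non-zero on a Zariski dense set of weights. This says nothing about the remaining weights, nor about representations of large slope.

For a single representation $\pi$, one can try to obtain a non-zero value by twisting. In arbitrary rank, Zhang \cite[Theorem 1.2]{Zhang} and Beuzart-Plessis--Liu--Zhang--Zhu \cite[Theorem 1.9]{BLZZ} show that a hermitian cuspidal representation of $\opn{GL}_N$ has a twist by \emph{some} cuspidal representation of $\opn{GL}_{N-1}$ with non-zero central value. Their theorems give no bound for the level of the twist. Results obtained by averaging, such as \cite{JanaNunes}, fix $\pi$ and let the conductor of the twist grow. Even for quadratic twists on $\opn{GL}_2$, the analytic bound of \cite{HK} for the first non-vanishing twist is a power of the weight.

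In this article we show that, for definite unitary groups of any rank, the level of the twist can be bounded in terms of the level of $\pi$ alone. There is no exceptional set of representations, and no condition on slopes or residual Galois representations. The proof is $p$-adic, and as in \cite{Graham} it rests on sphericity. In place of an eigenvariety we use the whole space of $p$-adic Hecke eigensystems.

\subsection{Statement of the results}

Let $F$ be a CM field whose maximal totally real subfield $F^+$ is not $\Q$. Let $W$ be a totally definite Hermitian space over $F$ of dimension $N \geq 2$, and put $\bG = \opn{Res}_{F^+/\Q}\opn{U}(W)$. Fix a compact open subgroup $K \subset \bG(\A_f)$. An automorphic representation $\pi = \pi_\infty \otimes \pi_f$ of $\bG(\A)$ has \emph{level $K$} if $\pi_f^K \neq 0$. We write $\opn{BC}(\pi)$ for its base-change to $\opn{GL}_N(\A_F)$.

\begin{theoremx}[\S \ref{GGPsec}] \label{ThmA}
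Let $W' \subset W$ be a hyperplane and $\bH = \opn{Res}_{F^+/\Q}\opn{U}(W')$. There exists a compact open subgroup $U \subset \bH(\A_f)$ with the following property. Let $\pi$ be any automorphic representation of $\bG(\A)$ of level $K$ such that $\opn{BC}(\pi)$ is cuspidal, and let $\rho$ be any irreducible representation of $\bH(\R)$ occurring in $\pi_\infty$. Then there is an automorphic representation $\sigma$ of $\bH(\A)$ of level $U$, with $\sigma_\infty \cong \rho$ and $\opn{BC}(\sigma)$ cuspidal, such that
\[
L(\opn{BC}(\pi) \times \opn{BC}(\sigma)^{\vee}, 1/2) \neq 0 .
\]
\end{theoremx}

The condition on $\rho$ says that its highest weight interlaces that of $\pi_\infty$. Only finitely many $\sigma$ have a given level and weight, so we obtain:

\begin{corollaryx} \label{CorB}
For each $\rho$ there are finitely many representations $\sigma_1, \dots, \sigma_R$ such that, for every $\pi$ as above with $\rho \subset \pi_\infty$, at least one of the values $L(\opn{BC}(\pi) \times \opn{BC}(\sigma_i)^{\vee}, 1/2)$ is non-zero.
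\end{corollaryx}

Here the set of twists stays fixed while the analytic conductor tends to infinity. Since no $\pi$ is excluded, both statements apply to thin families, such as the representations of symplectic type.

These results come from a statement about arbitrary spherical subgroups. As $\bG(\R)$ is compact, $\pi_\infty$ extends to an algebraic representation of $\bG(\CC)$. A connected subgroup $S \subset \bG_{\overline{\Q}}$ is \emph{spherical} if it has an open orbit on the flag variety. We call $\pi$ \emph{generic} if its components are generic at all finite places of $F^+$ which split in $F$. This holds whenever $\opn{BC}(\pi)$ is cuspidal.

\begin{theoremx}[\S \ref{TestSetSec}] \label{ThmC}
Let $S \subset \bG_{\overline{\Q}}$ be spherical. There exists a finite set $\Sigma \subset \bG(\A_f)$ with the following property. For every generic $\pi$ of level $K$, every non-zero $f \in \pi_f^K$ and every $S$-eigenvector $v \in \pi_\infty$, the automorphic form $v \otimes f$ is non-zero at some point of $\Sigma$.
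\end{theoremx}

One can view this as a Sturm bound for eigenforms which does not depend on the weight. Linear combinations of eigenforms satisfy no such bound, since they form spaces of unbounded dimension. The consequence for Friedberg--Jacquet subgroups is Corollary \ref{FJcor}.

The proof has three steps. We choose a large auxiliary prime $p$ and regard automorphic forms as functions on a compact $p$-adic manifold.
\begin{enumerate}
\item All eigensystems of level $K$ lie in one affinoid of the spectrum of the $p$-adic Hecke algebra. Completed homology over this affinoid has a characteristic variety in characteristic $p$. Using Sen theory, we show that each of its points spans, together with its Frobenius twist, a space of nilpotent matrices.
\item For spherical $S$, no line in the nilpotent cone through a general point $\xi$ has direction orthogonal to $\opn{Lie} S$. By (1), the equations expressing $S$-equivariance therefore isolate $\xi$ in the characteristic variety.
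\item We choose test vectors at $p$ which are localised at $\xi$. By (2), all of their Mahler coefficients are controlled by their values on a fixed finite set (Theorem \ref{MainEstimate}).
\end{enumerate}

\begin{remark}
Step (1) uses the infinitesimal characters of Dospinescu--Pa\v{s}k\={u}nas--Schraen \cite{DPS} and Pa\v{s}k\={u}nas--Quast \cite{PQ}, and Pan's observation \cite{Pan} that Hecke algebras act analytically. The idea of reading off equations in characteristic $p$ from Casimir operators at critical radii is taken from Sorgdrager \cite{Sor}, who treats $\opn{GL}_2$ and its inner form. For those groups, Zhao--Hu \cite{ZH} prove related finiteness results for restriction to tori. Step (2) is modelled on the theorem of Laumon and Ginzburg that the global nilpotent cone is Lagrangian \cite{Laumon, Ginzburg}. Localised test vectors go back to Howe, and are applied to periods by Nelson--Venkatesh \cite{NV}.
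\end{remark}

\begin{remark}
The results have two limitations. First, $U$ and $\Sigma$ come from noetherian arguments, and we give no explicit bound for them. Second, the element $\xi$ has to be in general position, so in higher rank we cannot force the twisting form to be a character. In particular, we do not prove that the $p$-adic $L$-function of \cite{Graham} is non-zero.
\end{remark}

\subsection{Notation}

The following notation is used throughout.
\begin{itemize}
\item $G$ is the product of $[F^+:\Q]$ copies of $\opn{GL}_N$ over $\Z$, and $\fg$ is its Lie algebra. We write $X_1, \dots, X_d$ for the basis of elementary matrices, and identify $\fg$ with its dual by the trace form.
\item $\cN \subset \fg$ is the nilpotent cone. Its geometric fibres are irreducible of dimension $\delta = [F^+:\Q](N^2-N)$.
\item $S$ is a fixed spherical subgroup, and $E \subset \CC$ is a number field over which $\bG$ is split and $S$ is defined. We fix an isomorphism $\bG_E \cong G_E$ and put $\fs = \opn{Lie} S \cap \fg_{\cO_E}$, with annihilator $\fs^\perp \subset \fg_{\cO_E}$.
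\item For $\eta \in \fg(\overline{\F}_p)$, we obtain $\eta^{(p)}$ by raising every entry of $\eta$ to the $p$-th power.
\item Automorphic representations are irreducible spaces of automorphic forms, and eigenvectors are non-zero.
\end{itemize}

\section{Preliminaries}

\subsection{The auxiliary prime}

\begin{definition}
A geometric point $\xi$ of $\cN_{\cO_E}$ is \emph{transverse} if there is no non-zero $u \in \fs^\perp$ such that $\xi + tu$ is nilpotent for all $t$.
\end{definition}

The pairs $(\xi, u)$ excluded here form a closed subscheme of $\cN \times \mathbb{P}(\fs^\perp)$. Hence the transverse points form an open subscheme $\cN^\circ \subset \cN_{\cO_E}$. Sphericity is used only through the following result, whose proof is in Appendix \ref{AppA}.

\begin{theorem} \label{NoLines}
The set $\cN^\circ(\CC)$ is non-empty.
\end{theorem}

We say that $\xi \in \cN(\F_p)$ has \emph{elliptic corner} if, in each factor of $\fg$, its upper left block of size $N-1$ has irreducible characteristic polynomial.

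\begin{corollary} \label{RationalPoint}
For every degree one prime of $E$ of sufficiently large norm $p$, there exists $\xi \in \cN^\circ(\F_p)$ with elliptic corner.
\end{corollary}
\begin{proof}
By Theorem \ref{NoLines}, the complement of $\cN^\circ$ has $O(p^{\delta - 1})$ points over $\F_p$. It therefore suffices to find $\gg p^{\delta}$ nilpotent elements with elliptic corner.

Consider one factor and put $n = N-1$. There are $\gg p^{n^2}$ matrices $\tau \in M_n(\F_p)$ with irreducible characteristic polynomial, and every non-zero column vector $a$ is cyclic for such a $\tau$. The matrix $\left(\begin{smallmatrix} \tau & a \\ b & c \end{smallmatrix}\right)$ has characteristic polynomial
\[
(T - c)\det(T - \tau) - b \cdot \opn{adj}(T - \tau) \cdot a .
\]
Since $a$ is cyclic, the last term runs through all polynomials of degree less than $n$ as $b$ varies. So some choice of $(b, c)$ makes the matrix nilpotent. This gives $\gg p^{n^2 + n} = p^{N^2 - N}$ elements in each factor.
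\end{proof}

\begin{convention} \label{ChoiceOfP}
We fix a prime $p > N$ which splits completely in $E$ and $F$, and an isomorphism $\iota \colon \CC \to \Qpb$. This embeds $E$ in $\Q_p$ and identifies $\bG_{\Q_p}$ with $G_{\Q_p}$. We take $p$ so large that $K = K^p G(\Z_p)$ and Corollary \ref{RationalPoint} applies, and we fix $\xi$ as in that corollary. For $n \geq 1$, let $K_n$ be the kernel of $G(\Z_p) \to G(\Z/p^n)$.
\end{convention}

\subsection{Test vectors at \texorpdfstring{$p$}{p}}

For $m \geq 1$, fix a root of unity $\zeta_m \in \Qpb$ of order $p^{m+1}$. Define a character $\theta_m$ of $K_{m+1}/K_{m+2}$ by
\[
\theta_m(\exp(p^{m+1}X)) = \zeta_m^{\,p^m \opn{tr}(X\xi)}, \qquad X \in \fg(\Z_p).
\]
We also view it as a complex character via $\iota$.

\begin{lemma} \label{LocalLemma}
Every irreducible, unramified and generic representation of $G(\Q_p)$ contains a $\theta_m$-eigenvector.
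\end{lemma}
\begin{proof}
Choose a Borel subgroup $B \subset G_{\Z_p}$ whose Lie algebra modulo $p$ contains $\xi$. As $\xi$ is nilpotent, $\theta_m$ is trivial on $B(\Z_p) \cap K_{m+1}$. The representation is a full unramified principal series \cite[Theorem 9.7]{Zel}, so its restriction to $G(\Z_p)$ is $C^\infty(B(\Z_p) \backslash G(\Z_p))$. Take the function supported on $B(\Z_p)K_{m+1}$ and given there by $bk \mapsto \theta_m(k)$.
\end{proof}

\subsection{\texorpdfstring{$p$}{p}-adic automorphic forms} \label{PadicForms}

Let $\Omega = \bG(\Q) \backslash \bG(\A_f) / K^p$. The torsion-free group $K_1$ acts on $\Omega$ with finite stabilisers, hence freely. Let $\omega_1, \dots, \omega_h$ represent the orbits, and put $\Lambda = \Z_p[\![K_1]\!]$, with maximal ideal $\mathfrak{m}$. The space $M$ of $\Z_p$-valued measures on $\Omega$ is a free right $\Lambda$-module on the Dirac measures $\omega_i$. Integration satisfies $\langle \mu a, \varphi \rangle = \langle \mu, a \varphi \rangle$ for $a \in \Lambda$, where $K_1$ acts on functions by right translation.

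If $\Phi$ is an automorphic form and $g \in \bG(\A_f)$, then $g_\infty \mapsto \Phi(g_\infty, g)$ extends to a regular function on $\bG(\CC)$. Set
\[
\Phi^\flat(g) = \iota\, \Phi(\iota^{-1}(g_p), g).
\]
The map $\Phi \mapsto \Phi^\flat$ identifies $K^p$-invariant automorphic forms with locally algebraic functions $\Omega \to \Qpb$ (see \cite[\S 3.2]{Emerton}). For $k \in G(\Q_p)$, $v \in \pi_\infty$ and $f \in \pi_f^{K^p}$, one has
\[
k \cdot (v \otimes f)^\flat = (\iota^{-1}(k) v \otimes k f)^\flat .
\]
If $g_p = 1$, then $\Phi^\flat(g) = \iota \Phi(g)$. From now on we view $\pi_\infty$ and $\pi_f$ over $\Qpb$. We can then write $\pi_\infty = V \otimes_{\Z_p} \Qpb$ for an algebraic representation $V$ of $G_{\Z_p}$ which is free over $\Z_p$. The group $K_1$ acts trivially on $V/pV$.

\subsection{Distribution algebras} \label{DistAlg}

Put $g_i = \exp(pX_i)$ and $b_i = g_i - 1$. Every element of $\Lambda$ is uniquely a series $\sum_{\alpha} a_\alpha b^\alpha$, where $b^\alpha = b_1^{\alpha_1} \cdots b_d^{\alpha_d}$. The numbers $\langle \omega_i b^\alpha, \varphi \rangle$ are the Mahler coefficients of the function $(c_1, \dots, c_d) \mapsto \varphi(\omega_i g_1^{c_1} \cdots g_d^{c_d})$.

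For $r \in p^{\Q}$ with $1/p < r < 1$, let $D_r$ be the completion of $\Lambda[1/p]$ for the norm
\[
\Big\| \sum a_\alpha b^\alpha \Big\|_r = \sup_\alpha |a_\alpha| r^{|\alpha|}.
\]
By \cite[\S 4]{ST}, this norm is multiplicative, and the associated graded ring is a commutative polynomial ring over $\opn{gr} \Q_p$ in the symbols of the $b_i$. The limit $D = \varprojlim_r D_r$ is the algebra of locally analytic distributions on $K_1$. It contains the enveloping algebra of $\fg_{\Q_p}$, via $pX_i = \log(1 + b_i)$.

\section{Families of Hecke eigensystems}

In this section we place all the eigensystems of level $K$ in a single affinoid, and recall how the infinitesimal character varies over it.

\subsection{The Hecke algebra}

Fix a finite set of places of $F^+$ containing those above $p$ and those at which $K$ is not hyperspecial. Let $\TT \subset \opn{End}_\Lambda(M) = M_h(\Lambda)$ be the closed $\Z_p$-algebra generated by the spherical Hecke operators at the places outside this set which split in $F$. Each automorphic representation $\pi$ with $\pi_f^{K^p} \neq 0$ defines a character $x_\pi \colon \TT \to \Qpb$, such that $\langle t\mu, \Phi^\flat \rangle = x_\pi(t) \langle \mu, \Phi^\flat \rangle$ for $\Phi \in \pi^{K^p}$.

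\begin{proposition} \label{SenProp}
The ring $\TT$ is a finite product of complete noetherian local rings with finite residue fields. For each $C$ in the centre of the enveloping algebra of $\fg_{\Q_p}$, there is an analytic function $c$ on $\mathfrak{X} = (\opn{Spf} \TT)^{\mathrm{rig}}$ such that $C \Phi^\flat = c(x_\pi) \Phi^\flat$ for all $\pi$ and all $\Phi \in \pi^{K^p}$.
\end{proposition}
\begin{proof}
This is a combination of known results. By \cite[Corollaire 5.3]{Labesse}, each $\pi$ has a base-change which is compatible at the split, unramified and archimedean places. By \cite{CH}, there is then an $N$-dimensional $p$-adic representation of $\opn{Gal}(\overline{F}/F)$, unramified outside a fixed finite set, whose Frobenius polynomials are the Hecke polynomials of $\pi$ (see also \cite[\S 2]{Gue}). It is de Rham above $p$. Up to a sign and a shift independent of $\pi$, its Hodge--Tate weights are the coordinates of the infinitesimal character of $\pi_\infty$.

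Locally algebraic functions are dense in the continuous functions on $\Omega$, so the $x_\pi$ separate the elements of $\TT$. The Galois representations therefore glue to a continuous determinant with values in $\TT$ \cite[Example 2.32]{Chenevier}. The ideal $\TT \cap M_h(\mathfrak{m})$ is open and topologically nilpotent, so $\TT$ is semi-local. Each local factor is a quotient of a deformation ring of a determinant, and hence is noetherian \cite[Proposition 3.7]{Chenevier}.

Finally, \cite[Theorem 1.1]{PQ} states, in the case of $\opn{GL}_N$, that the Sen polynomial of a rigid analytic family of local Galois determinants has analytic coefficients. The eigenvalue of $C$ is a fixed polynomial in these coefficients.
\end{proof}

Let $t_1, \dots, t_s$ generate the ideal $\TT \cap M_h(\mathfrak{m})$. Then $\TT$ is finite over $\Z_p[\![T_1, \dots, T_s]\!]$ via $T_j \mapsto t_j$. If $\mathbb{B}$ denotes the open unit polydisc in the $T_j$, then $\cO(\mathfrak{X}) = \TT \otimes_{\Z_p[\![T]\!]} \cO(\mathbb{B})$.

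\begin{lemma} \label{Bounded}
If $\pi$ has level $K$, then $|x_\pi(t_j)| \leq |p|$ for all $j$.
\end{lemma}
\begin{proof}
Take $0 \neq f \in \pi_f^K$, and let $\mathcal{L} = (V \otimes f)^\flat$. This is a $\Lambda$-module, finite over $\Z_p$, with $\mathfrak{m} \mathcal{L} \subset p \mathcal{L}$. Choose $\varphi \in \mathcal{L}$ and $i$ so that $|\varphi(\omega_i)|$ is maximal. This maximum is non-zero. Writing $t_j \omega_i = \sum_l \omega_l a_l$ with $a_l \in \mathfrak{m}$, we get
\[
|x_\pi(t_j) \varphi(\omega_i)| = \Big| \sum_l (a_l \varphi)(\omega_l) \Big| \leq |p| \, |\varphi(\omega_i)|. \qedhere
\]
\end{proof}

\subsection{The action of the centre}

The entries of $t_j$ have norm at most $r$ in $D_r$, so elements of $\cO(\mathbb{B})$ can be evaluated at $(t_1, \dots, t_s)$. This gives a homomorphism $\cO(\mathfrak{X}) \to M_h(D)$, which we write as $c \mapsto c(t)$.

\begin{lemma} \label{CentreLemma}
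With $C$ and $c$ as in Proposition \ref{SenProp}, one has $c(t) \mu = \mu C$ for all $\mu \in D^h$.
\end{lemma}
\begin{proof}
The module $D^h$ is the dual of the space of locally analytic functions on $\Omega$. Both sides pair with $\Phi^\flat$, for $\Phi \in \pi^{K^p}$, to give $c(x_\pi) \langle \mu, \Phi^\flat \rangle$. Matrix entries form a global chart on $K_1$, so the functions $\Phi^\flat$ span a dense subspace of the locally analytic functions.
\end{proof}

\section{The characteristic variety}

We now restrict $M$ to the affinoid $|t_j| \leq |p|$ and study its support modulo $p$.

\subsection{Definition}

Let $A = \Z_p \langle y_1, \dots, y_s \rangle$ and $R = A[\![K_1]\!]$. Elements of $R$ are series $\sum a_\alpha b^\alpha$ with $a_\alpha \in A$. Filter $R/p$ by the order in the $b_i$. The graded ring is the polynomial ring $\F_p[y, z]$, where $z_i$ is the symbol of $b_i$.

We regard $\F_p[y, z]$ as the coordinate ring of $\A^s \times \fg$ over $\F_p$, with $z_i(\eta) = \opn{tr}(X_i \eta)$. More generally, for $X \in \fg(\Z_p)$ we write $\ell_X$ for the linear form $\eta \mapsto \opn{tr}(X \eta)$.

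\begin{definition}
Let $\cI \subset R^h$ be the $p$-saturation of the right submodule $\sum_j (t_j - p y_j) R^h$. Let $I \subset \F_p[y, z]^h$ be the module generated by the lowest order forms of elements of $\cI/p \subset (R/p)^h$. The \emph{characteristic variety} $Z \subset \A^s \times \fg$ is the support of $\F_p[y, z]^h / I$.
\end{definition}

Since $I$ is homogeneous in $z$, the variety $Z$ is stable under scaling in $\fg$.

\subsection{Critical radii}

For $m \geq 1$, put $\varpi = \zeta_m - 1$ and $r_m = |\varpi| = p^{-1/(p^m(p-1))}$. Let $R_m$ be the ring of series
\[
\sum_\alpha a_\alpha (b/\varpi)^\alpha, \qquad a_\alpha \in A \otimes_{\Z_p} \Z_p[\zeta_m], \quad a_\alpha \to 0 .
\]
It contains $R$, and $R_m[1/p]$ contains $D_{r_m}$. By \S \ref{DistAlg}, we can identify $R_m/\varpi$ with $\F_p[y, z]$ by sending $b_i/\varpi$ to $z_i$.

\begin{lemma} \label{Symbols}
Put $\kappa_m = \varpi^{p^m}/p^{m+1}$.
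\begin{enumerate}
\item The element $X_i/\kappa_m$ lies in $R_m$ and reduces to $(z_i - z_i^p)^{p^m}$.
\item Let $\gamma = \exp(p^{m+1}X)$ with $X \in \fg(\Z_p)$. Then $\varpi^{-p^m}(\gamma - \theta_m(\gamma))$ lies in $R_m$ and reduces to $(\ell_X - \ell_X(\xi))^{p^m}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $pX_i = \sum_{k \geq 1} (-1)^{k-1} (\varpi^k/k) (b_i/\varpi)^k$. The size of $\varpi^k/k$ is maximal exactly when $k = p^m$ or $k = p^{m+1}$. The ratio of these two coefficients is $\varpi^{p^m(p-1)}/p \equiv -1 \pmod{\varpi}$. This gives (1).

For (2), write $\exp(pX) = 1 + \varpi a$, where $a \in R_m$ reduces to $\ell_X$. Then $\gamma - 1 \equiv \varpi^{p^m} a^{p^m}$ modulo $p$, and $|p| < |\varpi^{p^m}|$. So $\varpi^{-p^m}(\gamma - 1)$ reduces to $\ell_X^{p^m}$. In the same way, $\varpi^{-p^m}(\theta_m(\gamma) - 1)$ reduces to $\ell_X(\xi) \in \F_p$.
\end{proof}

\begin{lemma} \label{Comparison}
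For all sufficiently large $m$, the module $R_m^h/\cI R_m$ has no $\varpi$-torsion, and the image of $\cI R_m$ in $\F_p[y, z]^h$ is $I$.
\end{lemma}
\begin{proof}
Choose $u_1, \dots, u_a \in \cI$ such that the lowest order forms $\overline{u}_k$ of their reductions generate $I$. Let $d_k$ be the degree of $\overline{u}_k$. By successive approximation, an element of $\cI/p$ of order at least $e$ can be written as $\sum u_k s_k$ with $s_k$ of order at least $e - d_k$. Since $\cI \cap pR^h = p\cI$, it follows that the $u_k$ generate $\cI$.

Choose homogeneous generators $\sum_k \overline{u}_k \overline{s}_{kl} = 0$, for $1 \leq l \leq a'$, of the relations among the $\overline{u}_k$. Say $\overline{s}_{kl}$ has degree $e_l - d_k$. By the two facts just used, these lift to relations $\sum_k u_k s_{kl} = 0$ in $R^h$, where $s_{kl}$ modulo $p$ equals $\overline{s}_{kl}$ plus terms of higher order.

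Suppose that an element $u \in R$ has order at least $e$ modulo $p$, and that $|p| < |\varpi|^e$. Then $\varpi^{-e} u$ lies in $R_m$, and its reduction is the degree $e$ part of $u$ modulo $p$. Hence, for large $m$, the matrices $(\varpi^{d_k - e_l} s_{kl})$ and $(\varpi^{-d_k} u_k)$ define a complex
\[
R_m^{a'} \xrightarrow{\ \psi' \ } R_m^a \xrightarrow{\ \psi \ } R_m^h
\]
whose reduction is exact in the middle and has image $I$ on the right. Here and below, $\cI R_m$ denotes the saturated submodule $R_m^h \cap \cI \cdot R_m[1/p]$, and it remains to check that this is the image of $\psi$. Suppose $\varpi \mu = \psi(\nu)$. Exactness modulo $\varpi$ gives $\nu = \psi'(\nu') + \varpi \nu''$, and so $\mu = \psi(\nu'')$. The image of $\psi$ is therefore saturated, as required.
\end{proof}

\subsection{Nilpotence}

\begin{proposition} \label{Nilpotence}
If $(y, \eta) \in Z(\overline{\F}_p)$, then every linear combination of $\eta$ and $\eta^{(p)}$ is nilpotent.
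\end{proposition}
\begin{proof}
Let $P \in \opn{Sym}(\fg_{\Z_p})$ be a non-leading coefficient of the characteristic polynomial on one factor of $\fg$. It is homogeneous of some degree $e$ with $1 \leq e \leq N < p$. Let $C$ be its symmetrisation. This element is central, and it is a $\Z_p$-linear combination of words of length $e$ in the $X_i$. By Lemma \ref{Symbols}(1), $C/\kappa_m^e$ lies in $R_m$ and reduces to the function $\eta \mapsto P(\eta - \eta^{(p)})^{p^m}$.

The ring $\cO(\mathfrak{X})$ acts on $R_m[1/p]^h$ on the left, commuting with the operators $t_j - py_j$. So it acts on $(R_m^h/\cI R_m)[1/p]$. For $\phi \in \cO(\mathbb{B})$ we have
\[
\phi(t) - \phi(py) = \sum_j (t_j - py_j) \phi_j(t, py)
\]
with $\phi_j \in \cO(\mathbb{B} \times \mathbb{B})$. This action therefore factors through $\TT \otimes_{\Z_p[\![T]\!]} A[1/p]$, where $T_j \mapsto py_j$. The latter algebra is finite over $A[1/p]$ and does not depend on $m$.

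Let $c$ be attached to $C$ as in Proposition \ref{SenProp}. Its image in this algebra satisfies a monic equation $c^k + a_1 c^{k-1} + \dots + a_k = 0$ with $a_j \in A[1/p]$. By Lemma \ref{CentreLemma},
\[
\omega_i \cdot (C^k + a_1 C^{k-1} + \dots + a_k) \in \cI R_m[1/p]
\]
for all $i$ and $m$. Divide by $\kappa_m^{ek}$. Since $|\kappa_m| \to \infty$, for large $m$ the result lies in $R_m^h$ and reduces to $\omega_i P(\eta - \eta^{(p)})^{kp^m}$. By Lemma \ref{Comparison}, this reduction belongs to $I$.

As $P$ was arbitrary, $\eta - \eta^{(p)}$ is nilpotent for all $(y, \eta) \in Z$. Replacing $\eta$ by $a\eta$ with $a \in \overline{\F}_p^\times$ shows that $\eta - a^{p-1} \eta^{(p)}$ is nilpotent. The multiples of these elements are Zariski dense in the span of $\eta$ and $\eta^{(p)}$.
\end{proof}

For the rest of the article, we fix $m$ such that Lemma \ref{Comparison} holds, and write $\theta = \theta_m$ and $r = r_m$. Let $\mathfrak{a} \subset \F_p[y, z]$ be the ideal of $\A^s \times \{\xi\}$, and set
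\[
Q = \F_p[y, z]^h \Big/ \Big( I + \sum_{X \in \fs_{\Z_p}} (\ell_X - \ell_X(\xi))^{p^m} \F_p[y, z]^h \Big).
\]

\begin{corollary} \label{Isolated}
There exist an integer $k_0 \geq 1$ and $q \in \F_p[z]$ with $q(\xi) = 1$, such that $q \mathfrak{a}^{k_0} Q = 0$.
\end{corollary}
\begin{proof}
Let $(y, \eta)$ be a geometric point in the support of $Q$. Then $\eta - \xi \in \fs^\perp$. Both $\xi$ and $\fs^\perp$ are defined over $\F_p$, so $\eta^{(p)} - \eta \in \fs^\perp$. By Proposition \ref{Nilpotence}, $\eta + t(\eta^{(p)} - \eta)$ is nilpotent for all $t$. If $\eta$ is transverse, this forces $\eta^{(p)} = \eta$.

Hence either $\eta = \xi$, or $\eta$ lies in the closed set
\[
(\cN \setminus \cN^\circ)_{\F_p} \cup (\cN(\F_p) \setminus \{\xi\}),
\]
which does not contain $\xi$. Choose $q_0 \in \F_p[z]$ vanishing on this set, with $q_0(\xi) = 1$. Then $q_0 \mathfrak{a}$ vanishes on the support of $Q$, so some power $(q_0 \mathfrak{a})^{k_0}$ kills $Q$. Take $q = q_0^{k_0}$.
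\end{proof}

\section{The uniform estimate}

None of the choices made so far depends on an automorphic representation. We now use them to bound all test vectors at once.

\subsection{Mahler coefficients of test vectors}

\begin{definition}
A \emph{test vector} is an automorphic form $\Phi = v \otimes f$ in a representation $\pi$ of level $K$, where $v \in \pi_\infty$ is an $S$-eigenvector and $f \in \pi_f^{K^p}$ is an eigenvector for $K_{m+1}$ with character $\theta$.
\end{definition}

Let $\Omega_0 \subset \Omega$ be the finite set of points $\omega_i g_1^{\alpha_1} \cdots g_d^{\alpha_d}$ with $\alpha \in \Z_{\geq 0}^d$ and $|\alpha| < k_0$.

\begin{theorem} \label{MainEstimate}
For every test vector $\Phi$, and all $i$ and $\alpha$, one has
\[
|\langle \omega_i b^\alpha, \Phi^\flat \rangle| \leq r^{|\alpha| - k_0} \max_{\omega \in \Omega_0} |\Phi^\flat(\omega)| .
\]
\end{theorem}
\begin{proof}
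Write $\Phi = v \otimes f$ and $\varphi = \Phi^\flat$. Let $\mathcal{W} = (\pi_\infty \otimes \mathcal{W}_0)^\flat$, where $\mathcal{W}_0$ is the representation of the finite group $K_1/K_{m+2}$ generated by $f$. For $\varphi' \in \mathcal{W}$, put
\[
\| \varphi' \| = \sup_{i, \alpha} |\langle \omega_i (b/\varpi)^\alpha, \varphi' \rangle| .
\]

We first check that this is finite. The action of $g_i$ on $\mathcal{W}_0$ is diagonalisable, and its eigenvalues are powers of $\zeta_m$. Its action on $V$ is trivial modulo $p$. So each $b_i/\varpi$ is power-bounded on the finite-dimensional space $\mathcal{W}$, and the ordered monomials $(b/\varpi)^\alpha$ are bounded. Thus $\| \cdot \|$ is a norm on $\mathcal{W}$. The values of $\varphi$ lie in a finite extension of $\Q_p$, so we may rescale to arrange that $\|\varphi\| = 1$, with the supremum attained.

By Lemma \ref{Bounded}, integration against $\varphi' \in \mathcal{W}$ extends to a continuous functional $\lambda_{\varphi'}$ on $R_m^h$, bounded by $\|\varphi'\|$, on which $y_j$ acts by $x_\pi(t_j)/p$. It kills the submodules $(t_j - py_j)R_m^h$, and hence it kills $\cI R_m$. Let
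\[
\overline{\lambda} \colon \F_p[y, z]^h \to \overline{\F}_p
\]
be the reduction of $\lambda_\varphi$. It is non-zero, and it kills $I$ by Lemma \ref{Comparison}.

For $\gamma = \exp(p^{m+1}X) \in K_{m+1}$, put $u_\gamma = \varpi^{-p^m}(\gamma - \theta(\gamma))$. Then
\begin{equation} \label{uAction}
\lambda_\varphi(\mu u_\gamma^n) = \lambda_{u_\gamma^n \varphi}(\mu), \qquad
u_\gamma^n \varphi = \theta(\gamma)^n \varpi^{-np^m} \big( (\gamma - 1)^n v \otimes f \big)^\flat .
\end{equation}
We use this in two ways.

Suppose first that $X \in \fs_{\Z_p}$. Then $\gamma \in S(\Q_p)$ acts on $v$ by a scalar, which is congruent to $1$ modulo $p$. So $\|u_\gamma \varphi\| \leq |p/\varpi^{p^m}| < 1$. By Lemma \ref{Symbols}(2), it follows that $\overline{\lambda}$ factors through $Q$.

Now let $X$ be arbitrary. We have $(\gamma - 1)V \subset pV$, so (\ref{uAction}) shows that $u_\gamma^n \varphi \to 0$ in $\mathcal{W}$. Hence $\|u_\gamma^n \varphi\| < 1$ for large $n$. Taking $X = X_1, \dots, X_d$, we find that $\overline{\lambda}$ kills $\mathfrak{a}^n Q$ for some $n \geq k_0$.

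The integer $n$ depends on $\Phi$. However, $q$ is a unit modulo $\mathfrak{a}^n$, so Corollary \ref{Isolated} gives $\mathfrak{a}^{k_0} Q = \mathfrak{a}^n Q$. Thus $\overline{\lambda}$ factors through $Q/\mathfrak{a}^{k_0} Q$. This is generated over $\F_p[y]$ by the $\omega_i z^\beta$ with $|\beta| < k_0$, and the $y_j$ act on $\overline{\lambda}$ by scalars. Therefore $\overline{\lambda}(\omega_l z^\beta) \neq 0$ for some $l$ and some $\beta$ with $|\beta| < k_0$.

The measure $\omega_l b^\beta$ is an integral combination of Dirac measures at points of $\Omega_0$. We conclude that
\[
\|\varphi\| = r^{-|\beta|} |\langle \omega_l b^\beta, \varphi \rangle| \leq r^{-k_0} \max_{\Omega_0} |\varphi| ,
\]
which is the required inequality.
\end{proof}

\subsection{Return to complex automorphic forms}

\begin{corollary} \label{TameSet}
There is a finite set $\Sigma^p \subset \bG(\A_f^p)$ on which no test vector vanishes identically.
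\end{corollary}
\begin{proof}
Let $\Phi$ be a test vector and $\varphi = \Phi^\flat$. By Theorem \ref{MainEstimate}, $\max_{\Omega_0} |\varphi|$ is non-zero, and for $\omega \in \Omega$ and $k \in K_1$ we have
\[
|\varphi(\omega k) - \varphi(\omega)| \leq \|k - 1\|_r \, r^{-k_0} \max_{\Omega_0} |\varphi| .
\]
Choose $n$ such that $\|k - 1\|_r < r^{k_0}$ for all $k \in K_n$. This is possible because elements of $K_n$ are $p^{n-1}$-th powers in $K_1$. If $|\varphi|$ attains its maximum over $\Omega_0$ at $\omega$, then $\varphi$ has no zero on $\omega K_n$.

By weak approximation, $\bG(\Q)$ is dense in $\bG(\Q_p)$. So each coset $\omega K_n$ contains the class of an element of $\bG(\A_f^p)$. Let $\Sigma^p$ consist of one such element for each $\omega \in \Omega_0$. At these points $\Phi^\flat = \iota \Phi$.
\end{proof}

\section{Non-vanishing of periods}

We can now prove the results stated in the introduction.

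\subsection{Proof of Theorem \ref{ThmC}} \label{TestSetSec}

By Bernstein's finiteness theorem \cite[\S 3]{Bernstein}, the space $C_c(K_{m+2} \backslash G(\Q_p) / G(\Z_p))$ is finitely generated over the spherical Hecke algebra. Hence there is a finite set $\Gamma \subset G(\Q_p)$ with the following property. In any irreducible unramified representation with spherical vector $w_0$, the $K_{m+2}$-invariants lie in the span of $\Gamma w_0$.

Let $\pi$, $v$ and $f$ be as in the theorem, and write $f = w_0 \otimes f^p$. By Lemma \ref{LocalLemma}, $\pi_p$ contains a $\theta$-eigenvector $w$. Then $v \otimes w \otimes f^p$ is a test vector, so it is non-zero at some $g \in \Sigma^p$. It is also a linear combination of the translates of $v \otimes f$ by elements of $\Gamma$. We can therefore take $\Sigma = \Sigma^p \cdot \Gamma$. \qed

\subsection{Proof of Theorem \ref{ThmA}} \label{GGPsec}

Choose the isomorphism $\bG_E \cong G_E$ so that $\bH$ corresponds to the upper left $\opn{GL}_{N-1}$ in each factor. Let $S$ be the upper triangular Borel subgroup of $\bH_E$. It is spherical in $\bG_E$; this is the geometric form of the fact that branching from $\opn{GL}_N$ to $\opn{GL}_{N-1}$ is multiplicity free. With $\Sigma^p$ as in Corollary \ref{TameSet}, put
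\begin{equation} \label{DefOfU}
U = \bH(\A_f) \cap \bigcap_{g \in \Sigma^p} g K^p K_{m+2} g^{-1} .
\end{equation}

Let $\pi$ and $\rho$ be as in the theorem, and let $v \in \pi_\infty$ be a highest weight vector of $\rho$. By Lemma \ref{LocalLemma}, there is a test vector $\Phi = v \otimes f$ in $\pi$. Choose $g \in \Sigma^p$ with $\Phi(g) \neq 0$, and let $\Phi_1 = g \cdot \Phi$. The restriction of $\Phi_1$ to $\bH(\A)$ has the following properties:
\begin{itemize}
\item it is non-zero, because $\Phi_1(1) = \Phi(g)$;
\item it is fixed by $U$, and generates $\rho$ under $\bH(\R)$;
\item the group $\bH(\Q_p) \cap K_{m+1}$ acts on it through $\theta$.
\end{itemize}
The quotient $[\bH] = \bH(\Q) \backslash \bH(\A)$ is compact, so this restriction has a non-zero orthogonal projection $\Phi_2$ to some automorphic representation $\sigma$. The form $\Phi_2$ inherits the last two properties. Hence $\sigma$ has level $U$, we have $\sigma_\infty \cong \rho$, and
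\begin{equation} \label{PeriodNonzero}
\int_{[\bH]} \Phi_1(x) \overline{\Phi_2(x)} \, dx = \int_{[\bH]} |\Phi_2(x)|^2 \, dx \neq 0 .
\end{equation}

We claim that $\sigma_p$ is supercuspidal. Otherwise it embeds in a representation induced from a proper standard parabolic subgroup $P$, with unipotent radical $U_P$. By the Iwasawa decomposition, a $\theta$-eigenvector in this induction is non-zero at some $k \in \bH(\Z_p)$. It is left invariant under $U_P$, so $\theta$ is trivial on $k^{-1}(U_P(\Q_p) \cap K_{m+1})k$. This says that the upper left corner of $\xi$ lies in $k^{-1} (\opn{Lie} P)(\F_p) k$. That is impossible, because $\xi$ has elliptic corner.

By \cite[Corollaire 5.3]{Labesse}, $\opn{BC}(\sigma)$ has a supercuspidal component, and hence is cuspidal. Both base-changes are conjugate self-dual and cohomological. They are therefore hermitian in the sense of \cite[Definition 1.5]{BLZZ}, since the sign of the Asai pole is determined by the archimedean parameter. In this situation, the Gan--Gross--Prasad conjecture is \cite[Theorem 1.8]{BLZZ}: if the period over $[\bH]$ is non-zero on $\pi \otimes \sigma^\vee$, then
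\[
L(\opn{BC}(\pi) \times \opn{BC}(\sigma^\vee), 1/2) \neq 0.
\]
(To match the set-up there, rescale the Hermitian form so that the complement of $W'$ has a vector of norm one.) The theorem now follows from (\ref{PeriodNonzero}). \qed

\subsection{Friedberg--Jacquet subgroups}

Finally, suppose that $N = 2n$ and that $W = W_1 \oplus W_2$ is an orthogonal decomposition into spaces of dimension $n$. Let $\bH = \opn{Res}_{F^+/\Q}(\opn{U}(W_1) \times \opn{U}(W_2))$.

\begin{corollary} \label{FJcor}
There is a compact open subgroup $U \subset \bH(\A_f)$ with the following property. Let $\pi$ be generic of level $K$, and let $\psi$ be a character of $\bH(\R)$ occurring in $\pi_\infty$. Then there exist $\Phi_1 \in \pi$ and a $U$-invariant automorphic form $\Phi_2$ on $\bH(\A)$, transforming by $\psi$ under $\bH(\R)$, such that
\[
\int_{[\bH]} \Phi_1(x) \overline{\Phi_2(x)} \, dx \neq 0 .
\]
\end{corollary}
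\begin{proof}
Take $S = \bH_E$, which is a symmetric subgroup and hence spherical. Define $U$ by (\ref{DefOfU}), and argue as in the proof of (\ref{PeriodNonzero}).
\end{proof}

\begin{remark}
The forms $\Phi_2$ allowed here make up a space of dimension at most $\# \bH(\Q) \backslash \bH(\A_f)/U$, whatever the weight of $\pi$. The periods of \cite{Graham} are the analogues, for an indefinite group, of the case where $\Phi_2$ is a character.
\end{remark}

\appendix

\section{Lines in the nilpotent cone} \label{AppA}

This appendix contains the proof of Theorem \ref{NoLines}. We work over $\CC$.

\subsection{Two dimension bounds}

Let $\cB$ be the flag variety of $G$. We identify $T^*\cB$ with the space of pairs $(\mathfrak{b}, u)$, where $u$ is a nilpotent element of the Borel subalgebra $\mathfrak{b}$. Let $\mu \colon T^*\cB \to \cN$ be the moment map $(\mathfrak{b}, u) \mapsto u$, let $\vartheta$ be the Liouville form, and put $\Theta = d\vartheta$. We use the following standard facts (see \cite[Chapter 3]{CG}).
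\begin{itemize}
\item The map $\mu$ is an isomorphism over the regular nilpotent orbit.
\item The fibres of $\mu$ over an orbit $O$ have dimension $\dim \cB - \frac{1}{2} \dim O$.
\item These fibres, and all of their subvarieties, are isotropic. Indeed, the product of a fibre with one of its points lies in the Steinberg variety, which is Lagrangian.
\end{itemize}

\begin{lemma} \label{SphericalBound}
For every nilpotent orbit $O$, one has $\dim(\fs^\perp \cap O) \leq \frac{1}{2} \dim O$.
\end{lemma}
\begin{proof}
By the theorem of Brion and Vinberg \cite{Brion}, the spherical subgroup $S$ has finitely many orbits on $\cB$. The variety $\mu^{-1}(\fs^\perp)$ is the union of their conormal bundles, so it has dimension $\dim \cB$. Now subtract the dimension of the fibres of $\mu$ over $O$.
\end{proof}

For a regular nilpotent element $\eta$, let $Z_\eta$ be the set of $u \in \fg$ such that $\eta + tu$ is nilpotent for all $t$. This is a closed cone in $\cN$. It is a fibre of the nilpotent bicone studied by Charbonnel--Moreau \cite{CM}.

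\begin{proposition} \label{Isotropy}
For every nilpotent orbit $O$, one has $\dim(Z_\eta \cap O) \leq \frac{1}{2} \dim O$.
\end{proposition}
\begin{proof}
Let $Y$ be a smooth dense open subset of an irreducible component of $Z_\eta \cap O$. We show that, after shrinking, $Y$ is isotropic for the Kirillov form $\Theta_O$ on $O$.

On an open neighbourhood of $Y \times \{0\}$ in $Y \times \A^1$, the element $\eta + tu$ is regular nilpotent, and so lies in a unique Borel subalgebra $\beta(u, t)$. The rational map $\beta \colon Y \times \mathbb{P}^1 \dashrightarrow \cB$ is defined outside a set of codimension at least two. After shrinking $Y$, we may therefore assume that it is a morphism. By continuity, we obtain maps $Y \to T^*\cB$ given by
\[
\Psi_t(u) = (\beta(u, t), \eta + tu) \quad (t \in \CC), \qquad \Psi_\infty(u) = (\beta(u, \infty), u).
\]
The map $\Psi_0$ is constant.

Fix a tangent vector $\partial$ to $Y$ at $u$, and consider the function
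\[
a(t) = (\Psi_t^* \vartheta)(\partial) = \langle \eta + tu, \partial \beta(u, t) \rangle .
\]
It is regular on $\A^1$ and vanishes at $0$. Moreover, $a(t)/t$ is regular at $\infty$, where its value is $(\Psi_\infty^* \vartheta)(\partial)$. So $a(t)/t$ is constant. It follows that $\Psi_t^* \vartheta = t \Psi_\infty^* \vartheta$, and hence
\[
\Psi_t^* \Theta = t \, \Psi_\infty^* \Theta .
\]
Since $\Psi_0$ is constant, the differential of $\Psi_t$ is $O(t)$ as $t \to 0$. The left-hand side is therefore $O(t^2)$, and we conclude that $\Psi_\infty^* \Theta = 0$.

Locally in the analytic topology, we can write $\Psi_\infty(u) = g(u) \cdot s(u)$, where $g$ takes values in $G$ and $s$ takes values in one fibre of $\mu$. The moment map identity shows that vectors killed by $d\mu$ are orthogonal to $G$-orbits, and that $\Theta$ restricts to $\pm \mu^* \Theta_O$ on these orbits. Thus $\Psi_\infty^* \Theta = \pm \Theta_O|_Y + s^* \Theta$. The last term vanishes because the fibre is isotropic, so $\Theta_O|_Y = 0$.
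\end{proof}

\subsection{Proof of Theorem \ref{NoLines}}

Fix a regular nilpotent element $\eta$, and let $O$ be a non-zero nilpotent orbit. The group $G$ acts transitively on $O$. By Kleiman's theorem \cite{Kleiman}, for $g$ in a dense open subset of $G$ the intersection $g Z_\eta \cap \fs^\perp \cap O$ has dimension at most
\[
\dim(Z_\eta \cap O) + \dim(\fs^\perp \cap O) - \dim O \leq 0 .
\]
This intersection is stable under scaling and does not contain $0$, so it is empty. There are finitely many orbits $O$, and $gZ_\eta = Z_{g\eta}$. Hence $Z_{g\eta} \cap \fs^\perp = \{0\}$ for general $g$, which means that $g\eta$ is transverse. \qed

\end{document}
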